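\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{Quantum query complexity of hidden subgroup problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the quantum query complexity of the hidden subgroup problem for every finite group $G$, including the leading constant. Let $\kappa$ be the least number such that, for each prime $p$, no element of $G$ has more than $p^{\kappa}$ distinct $p$-th roots. We show that $\kappa-\log_2\kappa-O(1)$ queries are necessary for any adaptive algorithm, and that $\kappa+\log_2\kappa+O(1)$ coset states are sufficient. The standard method is therefore asymptotically query-optimal for every group. Query bounds tight up to a constant factor were known for abelian groups, where $\kappa$ is the rank. As applications, the dihedral problem has query complexity $(1+o(1))\log_2N$, the problem over $S_n$ has query complexity $(\frac12+o(1))\,n\log_2 n$, and Simon's problem requires $n-\log_2 n-O(1)$ queries. The lower bound comes from viewing the oracles as a group and counting the accessible characters that have a given restriction to a subgroup.
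\end{abstract}

\section{Introduction}

A function on a group \emph{hides} a subgroup $H$ if its level sets are the left cosets of $H$. In the hidden subgroup problem a quantum computer may evaluate such a function in superposition and must find $H$. Simon's problem \cite{Simon} and period finding are of this kind, and the dihedral and symmetric groups tie the problem to lattices and to graph isomorphism. Nearly all known algorithms use the oracle in the same way, called the \emph{standard method}: they evaluate the function on a uniform superposition, discard the value, and work with the resulting \emph{coset state}. How many evaluations are needed for a given group, and how much is lost by spending them all on coset states?

This paper answers both questions for every finite group $G\neq 1$. The answer depends on a single number,
\begin{equation}\label{eq:kappa}
\kappa(G)=\max_{p\text{ prime},\ h\in G}\ \log_p\#\{g\in G: g^p=h\},
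\end{equation}
which we call the \emph{root rank} of $G$. Write $Q(G)$ for the bounded error query complexity and $S(G)$ for the number of coset states needed. With $\kappa=\kappa(G)$, we prove that
$$
\kappa-\log_2\kappa-c\ \le\ Q(G)\ \le\ S(G)\ \le\ \kappa+\log_2\kappa+c
$$
for an absolute constant $c$. We obtain a similar formula for deciding whether $H$ is trivial, and we show that the exact query complexity is $\Theta(\kappa)$.

Koiran, Nesme and Portier proved a lower bound of about $n/8$ queries for Simon's problem \cite{KNP05}. They went on to show that the query complexity of an abelian group is proportional to its rank \cite{KNP07}. This left the nonabelian case open. To our knowledge, the only growing query lower bounds available for a nonabelian group were those inherited from its abelian subquotients. These give $\Omega(n)$ for $S_n$ and only a constant for dihedral groups. In the other direction, Ettinger, H{\o}yer and Knill showed that $O(\log|G|)$ queries suffice with bounded error \cite{EHK99} and that $O(\log^4|G|)$ suffice with no error \cite{EHK04}.

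More is known when the algorithm receives only coset states. Bacon, Childs and van Dam found a threshold at $\log_2N$ copies for the dihedral group of order $2N$ \cite{BCvD}. Hayashi, Kawachi and Kobayashi proved that $\Theta(\log m/\log p)$ copies are needed for $m$ candidate subgroups of prime order $p$ \cite{HKK}. Childs and Wocjan treated hidden shifts \cite{CW}, and Zhou has recently treated generalized hidden shifts \cite{Zhou}. These are not query lower bounds, since an algorithm with oracle access can choose its inputs adaptively, compare function values and uncompute them. The two kinds of access are also compared by Liu, Carrasco, Eisert and Bellante \cite{LCEB}, for the abelian \emph{state} hidden subgroup problem.

Our lower bound builds on the key idea of Copeland and Pommersheim \cite{CP}, whose abelian case is due to Zhandry \cite{Zh15a}. When the oracles form a group, $t$ queries can access only the characters in the $t$-th tensor power of the oracle representation. In the abelian case, the chance of identifying a coset of a fixed subgroup of oracles is then governed by the number of these characters that share a restriction to the subgroup. In our problem the subgroup of oracles is itself the unknown, and the restriction classes are far too large to give a bound. We discard the characters responsible for the large classes, and show that for most candidate subgroups the algorithm cannot notice the change. The bookkeeping uses the Fourier purification behind Zhandry's compressed oracles \cite{Zh19} and a hybrid argument in the style of \cite{BBBV}. Our upper bound uses the cyclic subgroup tests of \cite{EHK99}, applied to random elements and stopped early.

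Section \ref{sec:2} sets up the model and collects the tools. Section \ref{sec:3} proves a lower bound for detecting a hidden partition, and Section \ref{sec:4} applies it to subgroups of prime order and to hidden shifts. The main result, Theorem \ref{thm:main}, is proved in Section \ref{sec:5}. Section \ref{sec:6} works out new examples, and Section \ref{sec:7} revisits examples from the literature.

We need only the characters of finite abelian groups and elementary group theory, together with three published results: Lemmas \ref{lem:inj} and \ref{lem:gao} and Theorem \ref{thm:luc}. We count queries only, and make no claim that our measurements can be implemented efficiently.

\section{Learning a hidden subgroup from an oracle}\label{sec:2}

Fix a nontrivial finite group $G$ and a finite abelian group $A$ of labels with $|A|\ge|G|$. A function $f:G\to A$ hides $H\le G$ if $f(g)=f(g')$ exactly when $gH=g'H$. We let $Q(G)$ be the least number of queries with which an algorithm outputs $H$ with probability at least $2/3$, for every $H$ and every $f$ hiding $H$. The exact query complexity $Q_E(G)$ is defined in the same way with probability $1$. All our bounds hold for every choice of $A$, with the same constants.

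One query produces the state $|G|^{-1/2}\sum_g\ket{g,f(g)}$. Its first register is in the coset state
$$
\sigma_H=\frac1{|G|}\sum_{g\in G}\ket{gH}\bra{gH},\qquad \ket{gH}=|H|^{-1/2}\sum_{h\in H}\ket{gh}.
$$
Let $S(G)$ be the least $t$ for which some measurement of $\sigma_H^{\otimes t}$ returns $H$ with probability at least $2/3$ for every $H$. Clearly $Q(G)\le S(G)$. One consequence of our results is a near converse.

\begin{thm}\label{thm:standard}
For every nontrivial finite group, $S(G)\le Q(G)+2\log_2Q(G)+O(1)$, where the implied constant is absolute.
\end{thm}

The proof is in Section \ref{sec:5}.

\subsection{Query algorithms: definitions}

It is convenient to allow any finite domain $X$. The oracle for $f:X\to A$ is
$$
O_f\ket{x,a,z}=\ket{x,a+f(x),z},
$$
acting on $\V=\C^X\otimes\C^A\otimes\C^N$, where $\C^N$ is a workspace. A \emph{$t$-query algorithm} consists of a unit vector $\psi_0\in\V$, unitaries $U_1,\dots,U_t$ on $\V$, and a projective measurement. The measurement is applied to $\psi_t(f)$, where $\psi_0(f)=\psi_0$ and $\psi_{i+1}(f)=U_{i+1}O_f\psi_i(f)$. A controlled query costs one query, because $O_f$ fixes the uniform superposition over $A$. So does $O_f^{-1}$, which is $O_f$ conjugated by $a\mapsto-a$.

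We will label cosets at random, without insisting that the labels be distinct. The next result justifies this.

\begin{lem}[Zhandry {\cite[Section 3.1]{Zh15b}}]\label{lem:inj}
There is an absolute constant $c_0$ with the following property. If $|Y|\le|A|$, then the acceptance probabilities of a $t$-query algorithm on a uniformly random function $Y\to A$ and on a uniformly random injection $Y\to A$ differ by at most $c_0t^3/|A|$.
\end{lem}

The cited result is for $|Y|=|A|$, and the general case follows by restricting the domain. The group law on $A$ affects only $c_0$, since one law can simulate another with two queries.

\subsection{The group of oracles}

The functions $X\to A$ form an abelian group $F=A^X$, and $f\mapsto O_f$ is a representation of $F$. Write the dual group $\widehat A$ additively. In the basis $\ket y=|A|^{-1/2}\sum_a\overline{y(a)}\ket a$, $y\in\widehat A$, we have
$$
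O_f\ket{x,y,z}=y(f(x))\ket{x,y,z}.
$$
The characters of $F$ are indexed by $D\in\widehat F=\widehat A^X$, through $\chi_D(f)=\prod_xD(x)(f(x))$. The \emph{weight} $|D|$ is the size of $\supp D=\{x:D(x)\ne0\}$. We write $y\delta_x$ for the element of $\widehat F$ that equals $y$ at $x$ and $0$ elsewhere. As in \cite[Section 7.2]{CP}, the characters accessible with $t$ queries have weight at most $t$. We record this in purified form. On $\V\otimes\C^{\widehat F}$ define the unitary
$$
O\,\ket{x,y,z}\ket D=\ket{x,y,z}\ket{D+y\delta_x},
$$
and put $\Psi_0=\psi_0\otimes\ket0$ and $\Psi_{i+1}=U_{i+1}O\Psi_i$. A vector \emph{has weight at most $w$} if it involves only basis vectors with $|D|\le w$.

\begin{lem}\label{lem:pure}
The unit vector $\Psi_i$ has weight at most $i$. For every projection $\Pi$ on $\V$, the average of $\|\Pi\psi_t(f)\|^2$ over $f\in F$ is $\|\Pi\Psi_t\|^2$.
\end{lem}

\begin{proof}
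Each application of $O$ changes the weight by at most one. Write $\Psi_i=\sum_D\psi_{i,D}\otimes\ket D$. Since $y(f(x))\chi_D(f)=\chi_{D+y\delta_x}(f)$, induction gives $\psi_i(f)=\sum_D\chi_D(f)\psi_{i,D}$. Now use the orthogonality of characters.
\end{proof}

\subsection{Testing coset states}

For $K\le G$ let $P_K=|K|^{-1}\sum_{k\in K}\tau_k$, where $\tau_k\ket g=\ket{gk^{-1}}$. This is the projection onto the span of the states $\ket{gK}$, and $\sigma_H=|H|P_H/|G|$. The \emph{$K$-test} on $t$ copies is the measurement $\{P_K^{\otimes t},I-P_K^{\otimes t}\}$, and it \emph{passes} on the first outcome. It \emph{errs} if it passes although $K\not\le H$, or fails although $K\le H$. The same copies can serve for many tests, by the quantum union bound.

\begin{lem}[Gao \cite{Gao}]\label{lem:gao}
If $\rho$ is a density operator and $\Pi_1,\dots,\Pi_j$ are projections, then
$$
\Tr(\Pi_j\cdots\Pi_1\,\rho\,\Pi_1\cdots\Pi_j)\ge1-4\sum_i\bigl(1-\Tr(\Pi_i\rho)\bigr).
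$$
\end{lem}

\begin{lem}\label{lem:tests}
Suppose the tests for $K_1,\dots,K_j$ are applied in turn to $\sigma_H^{\otimes t}$. The probability that some test errs is at most
$$
4\sum_{i:\,K_i\not\le H}|K_i:K_i\cap H|^{-t}.
$$
\end{lem}

\begin{proof}
The trace of $\tau_g$ is $|G|$ if $g=1$ and $0$ otherwise. Hence $\Tr(\sigma_HP_K)=|K\cap H|/|K|$. Apply Lemma \ref{lem:gao} to the projections onto the correct outcomes.
\end{proof}

\section{Few queries cannot detect a hidden partition}\label{sec:3}

Let $r\ge2$. An \emph{$(m,r)$-system} on $X$ is a set $\LL$ of $m$ partitions of $X$ such that
\begin{itemize}
\item every block of every $L\in\LL$ has at most $r$ points, and
\item any two distinct points lie in a common block for at most one $L\in\LL$.
\end{itemize}
Write $X/L$ for the set of blocks of $L$ and $[x]$ for the block containing $x$. The functions that are constant on blocks form a subgroup $F_L\cong A^{X/L}$ of $F$. We compare two experiments. In the first, $f$ is uniform in $F$. In the second, $L$ is uniform in $\LL$ and $f$ is uniform in $F_L$.

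\begin{thm}\label{thm:partition}
Let $\LL$ be an $(m,r)$-system, let $t\ge1$, and put $\eta=\sqrt{t\,r^t/m}$. For every $t$-query algorithm the following hold.
\begin{enumerate}
\item Its acceptance probabilities in the two experiments differ by at most $10\eta$.
\item In the second experiment, it outputs $L$ with probability at most $36\eta^2$.
\end{enumerate}
\end{thm}

The characters of $F_L$ are indexed by $E\in\widehat{F_L}=\widehat A^{X/L}$, with weight defined as before. The restriction of $\chi_D$ to $F_L$ is indexed by $D^{\downarrow}$, where
$$
D^{\downarrow}(b)=\sum_{x\in b}D(x).
$$
Many characters of small weight can have the same restriction. For example, $y\delta_x-y\delta_{x'}$ restricts to the trivial character whenever $[x]=[x']$. To exclude these, call $D$ \emph{$L$-separated} if $\supp D$ meets each block of $L$ in at most one point. Define the \emph{truncated restriction} $R_L:\C^{\widehat F}\to\C^{\widehat{F_L}}$ by
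$$
R_L\ket D=\begin{cases}\ket{D^{\downarrow}}&\text{if $D$ is $L$-separated,}\\0&\text{otherwise.}\end{cases}
$$
We use the same symbol for $I_{\V}\otimes R_L$.

\begin{lem}\label{lem:classes}
The map $R_L$ preserves weight, $R_L\ket0=\ket0$, and $R_L^*\ket0=\ket0$. If $v$ has weight at most $w$, then $\|R_Lv\|\le r^{w/2}\|v\|$.
\end{lem}

\begin{proof}
An $L$-separated $D$ with $D^\downarrow=E$ amounts to a choice of one point in each block of $\supp E$. Thus $|D|=|E|$, and there are at most $r^{|E|}$ such $D$. For $E=0$ the only one is $D=0$. The operator $R_LR_L^*$ is diagonal, and its entry at $E$ is the number of such $D$. The norm bound follows.
\end{proof}

The purified oracle for $F_L$ is the unitary
$$
O_L\ket{x,y,z}\ket E=\ket{x,y,z}\ket{E+y\delta_{[x]}}.
$$
The full restriction map would intertwine $O$ with $O_L$ exactly. The truncated one does not, but a given vector can witness the failure for only a few $L$. This is the only place where the second condition on a system is used.

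\begin{lem}\label{lem:comm}
Put $C_L=O_LR_L-R_LO$. If $v$ has weight at most $w$, then
$$
\sum_{L\in\LL}\|C_Lv\|^2\le2w\,r^w\|v\|^2.
$$
\end{lem}

\begin{proof}
Consider a basis vector $e=\ket{x,y,z}\ket D$ with $|D|\le w$, and put $D'=D+y\delta_x$. Let $s(\cdot)$ be the indicator of being $L$-separated. Since $D'^{\downarrow}=D^{\downarrow}+y\delta_{[x]}$, we have
$$
C_Le=\bigl(s(D)-s(D')\bigr)\ket{x,y,z}\ket{D'^{\downarrow}}.
$$
Let $B_L^+$ project onto the basis vectors with $s(D)=1$ and $s(D')=0$. Let $B_L^-$ project onto those with $s(D)=0$ and $s(D')=1$. These projections are mutually orthogonal, and
$$
C_L=O_LR_LB_L^+-R_LOB_L^-.
$$
If $s(D)=0$ and $s(D')=1$, then $\supp D\not\subseteq\supp D'$. As $D$ and $D'$ differ only at $x$, this gives $\supp D'=\supp D\setminus\{x\}$. So $OB_L^-v$ has weight at most $w$, as does $B_L^+v$. With $B_L=B_L^++B_L^-$, Lemma \ref{lem:classes} gives
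$$
\|C_Lv\|\le r^{w/2}\bigl(\|B_L^+v\|+\|B_L^-v\|\bigr)\le\sqrt2\,r^{w/2}\|B_Lv\|.
$$
If $B_Le=e$, then changing $D$ at $x$ changes whether it is $L$-separated. Hence some $x'\in\supp D$ with $x'\ne x$ lies in the block of $L$ containing $x$. There are at most $w$ choices of $x'$, and the pair $\{x,x'\}$ determines $L$. So $B_Le=e$ for at most $w$ partitions $L$. The projections $B_L$ are diagonal in our basis, and therefore $\sum_L\|B_Lv\|^2\le w\|v\|^2$.
\end{proof}

Now fix a $t$-query algorithm. Define $\Phi_0^L=\psi_0\otimes\ket0$ and $\Phi^L_{i+1}=U_{i+1}O_L\Phi_i^L$. Lemma \ref{lem:pure} and its proof apply to these vectors, with $F_L$ in place of $F$. We assemble them in the space $\bigoplus_L\V\otimes\C^{\widehat{F_L}}$ by setting
$$
\Phi_i=m^{-1/2}\bigoplus_L\Phi_i^L,\qquad \widetilde O=\bigoplus_LO_L,\qquad Rv=m^{-1/2}\bigoplus_LR_Lv.
$$
Thus $\Phi_i$ is a unit vector of weight at most $i$ that purifies the second experiment, and $\Phi_{i+1}=U_{i+1}\widetilde O\Phi_i$. Operators on $\V$ commute with $R$ and $R^*$. The map $R$ need not be close to an isometry. Nevertheless it carries the first purification close to the second, and its adjoint carries the second close to the first.

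\begin{lem}\label{lem:forward}
$\|\Phi_t-R\Psi_t\|\le5\eta$.
\end{lem}

\begin{lem}\label{lem:backward}
$\|R^*\Phi_t-\Psi_t\|\le5\eta$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:partition} from Lemmas \ref{lem:forward} and \ref{lem:backward}]
Let $\Pi$ be the accepting projection on $\V$. Since $\Pi$ commutes with $R$,
$$
\langle\Phi_t,\Pi\Phi_t\rangle-\langle\Psi_t,\Pi\Psi_t\rangle
=\langle\Pi\Phi_t,\Phi_t-R\Psi_t\rangle+\langle R^*\Phi_t-\Psi_t,\Pi\Psi_t\rangle.
$$
Each term on the right has absolute value at most $5\eta$. This proves (1).

For (2), let $\Pi_L$ be the projection on $\V$ for the outcome $L$, and let $\widetilde\Pi=\bigoplus_L\Pi_L$. The success probability is $\|\widetilde\Pi\Phi_t\|^2$. By Lemma \ref{lem:classes},
$$
\|\widetilde\Pi R\Psi_t\|^2=\frac1m\sum_L\|R_L\Pi_L\Psi_t\|^2\le\frac{r^t}m\sum_L\|\Pi_L\Psi_t\|^2\le\eta^2.
$$
Hence $\|\widetilde\Pi\Phi_t\|\le\eta+5\eta$.
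\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:forward}]
Put $C=\widetilde OR-RO$ and $\epsilon_w=\sqrt{2wr^w/m}$. By Lemma \ref{lem:comm}, $\|Cv\|\le\epsilon_w\|v\|$ whenever $v$ has weight at most $w$. Since $r\ge2$,
\begin{equation}\label{eq:sum}
\sum_{w=0}^t\epsilon_w\le\frac{\sqrt2}{1-2^{-1/2}}\,\eta<5\eta.
\end{equation}
We have $\Phi_0=R\Psi_0$ and
$$
\Phi_{i+1}-R\Psi_{i+1}=U_{i+1}\bigl(\widetilde O(\Phi_i-R\Psi_i)+C\Psi_i\bigr).
$$
So the error grows by at most $\epsilon_i$ in this step, and \eqref{eq:sum} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:backward}]
By Lemma \ref{lem:classes}, $R^*\Phi_0=\Psi_0$. Put $C'=R^*\widetilde O-OR^*$. Then
$$
R^*\Phi_{i+1}-\Psi_{i+1}=U_{i+1}\bigl(O(R^*\Phi_i-\Psi_i)+C'\Phi_i\bigr).
$$
By \eqref{eq:sum} it suffices to show that $\|C'\Phi_i\|\le\epsilon_{i+1}$. Let $J$ be the involution $\ket{x,y,z}\mapsto\ket{x,-y,z}$ of $\V$. Conjugation by $J$ inverts both $O$ and $\widetilde O$, so
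$$
C'^*=\widetilde O^{-1}R-RO^{-1}=JCJ.
$$
The vector $v=C'\Phi_i$ has weight at most $i+1$, because $R^*$ preserves weight and each oracle changes it by at most one. Therefore
$$
\|v\|^2=\langle\Phi_i,JCJv\rangle\le\epsilon_{i+1}\|v\|.\qedhere
$$
\end{proof}

We now return to distinct labels. Say that $f$ \emph{hides} $L$ if its level sets are exactly the blocks of $L$.

\begin{cor}\label{cor:lower}
There is an absolute constant $c_1$ with the following property. Let $\LL$ be an $(m,r)$-system on $X$ with $|A|\ge|X|$, and suppose that $\ell=\log_rm$ satisfies $1\le\ell\le\log_2|A|$. Then each of the following tasks requires at least $\ell-\log_r\ell-c_1$ queries with error at most $1/3$:
\begin{enumerate}
\item deciding whether $f$ is injective or hides a member of $\LL$;
\item identifying $L$, given that $f$ hides some $L\in\LL$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose $n_0$ so that $c_0(\log_2n)^3/n\le1/24$ for all $n\ge n_0$, and take $c_1=\max(11,\log_2n_0)$. If $|A|<n_0$ there is nothing to prove, so assume $|A|\ge n_0$. Consider an algorithm with $t\ge1$ queries. We may assume $t\le\ell$.

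Apply Lemma \ref{lem:inj} with $Y=X$ and with $Y=X/L$. Passing from distinct random labels to independent random labels changes the probability of any outcome by at most $1/24$. In case (1), Theorem \ref{thm:partition} gives $10\eta\ge1/3-2/24=1/4$. In case (2) it gives $36\eta^2\ge2/3-1/24$. In both cases $\ell r^t\ge tr^t\ge m/1600$. Hence $t\ge\ell-\log_r\ell-11$.
\end{proof}

\section{Application to subgroups of prime order and hidden shifts}\label{sec:4}

In the most studied promise problems, the hidden subgroup belongs to a known list of subgroups of prime order. For these, the coset state bound of \cite{HKK} holds against all query algorithms, with leading constant one.

\begin{thm}\label{thm:prime}
Let $\mathcal C$ be a set of $m\ge p$ subgroups of $G$ of prime order $p$, and let $\ell=\log_pm$. Consider either identifying a hidden $H\in\mathcal C$, or deciding whether $H=1$ or $H\in\mathcal C$. Then $\ell-\log_p\ell-c_1$ queries are necessary, and $\lceil\log_p(12m)\rceil$ coset states are sufficient.
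\end{thm}

\begin{proof}
Distinct members of $\mathcal C$ intersect trivially. So their partitions of $G$ into left cosets form an $(m,p)$-system, and $m\le|G|$. Corollary \ref{cor:lower} gives the lower bound. For the upper bound, apply the $K$-test for every $K\in\mathcal C$. By Lemma \ref{lem:tests}, some test errs with probability at most $4mp^{-t}$.
\end{proof}

In the \emph{hidden shift problem} over a finite group $\Gamma$, we query $f:\{0,1\}\times\Gamma\to A$, where $|A|\ge2|\Gamma|$. The functions $f(0,\cdot)$ and $f(1,\cdot)$ are injective. Either their images are disjoint, or there is an $s\in\Gamma$ with $f(1,x)=f(0,sx)$ for all $x$. Here the structure of the group turns out not to matter.

\begin{thm}\label{thm:shift}
Let $\ell=\log_2|\Gamma|\ge1$. Both deciding whether a shift exists and finding it have query complexity between $\ell-\log_2\ell-c_1$ and $\ell+5$.
\end{thm}

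\begin{proof}
For $u\in\Gamma$, let $L_u$ be the partition into the pairs $\{(0,ux),(1,x)\}$. These partitions form a $(|\Gamma|,2)$-system, which gives the lower bound.

Let $T_u$ be the permutation matrix that swaps the two points in each block of $L_u$. Query the uniform superposition and discard the label. The projection $(I+T_u)/2$ accepts the resulting state with probability $1$ if $u$ is the shift, and with probability $1/2$ otherwise. Test every $u$ on the same $t$ copies. By Lemma \ref{lem:gao} the error probability is at most $4|\Gamma|2^{-t}$, which is below $1/3$ for $t=\lceil\ell\rceil+4$.
\end{proof}

\section{Query complexity of the hidden subgroup problem}\label{sec:5}

We now drop the promise. Recall the root rank $\kappa=\kappa(G)$ from \eqref{eq:kappa}. By Cauchy's theorem $\kappa\ge1$, and clearly $\kappa\le\log_2|G|$.

\begin{thm}\label{thm:main}
There is an absolute constant $c$ such that, for every nontrivial finite group $G$,
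$$
\kappa-\log_2\kappa-c\ \le\ Q(G)\ \le\ S(G)\ \le\ \kappa+\log_2\kappa+14.
$$
\end{thm}

Informally, the hardest task is to tell a cyclic subgroup $\langle h\rangle$ from the cyclic subgroups generated by the $p$-th roots of $h$. Each query cuts down the candidates by a factor of about $p$. No configuration of subgroups, cyclic or not, is appreciably harder.

Theorem \ref{thm:standard} follows at once. The lower bound gives $\kappa=O(Q(G))$, and so
$$
S(G)-Q(G)\le2\log_2\kappa+O(1)\le2\log_2Q(G)+O(1).
$$

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm:main}, lower bound]
Take $c=c_1+3$. We may assume $\kappa\ge3$. Choose a prime $p$ and an element $h$ with $p^\kappa$ distinct $p$-th roots, and put $K=\langle h\rangle$.

If $g^p=h$, then either $g\in K$ or $K$ has index $p$ in $\langle g\rangle$. A cyclic group contains at most $p$ solutions of $g^p=h$. So at most $p$ roots lie in $K$. The remaining roots generate $m$ distinct subgroups $H_1,\dots,H_m$, each containing $K$ with index $p$, where
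$$
p^{\kappa}\ge m\ge\frac{p^\kappa-p}p\ge p^{\kappa-2}.
$$
Since the index is prime, $H_i\cap H_j=K$ for $i\ne j$.

Let $X=G/K$. Each $H_i$ defines a partition $L_i$ of $X$ into blocks of size $p$, in which $gK$ and $g'K$ share a block if and only if $g^{-1}g'\in H_i$. If they share a block in both $L_i$ and $L_j$ with $i\neq j$, then $g^{-1}g'\in K$ and the two points coincide. So the $L_i$ form an $(m,p)$-system.

A function on $X$ lifts to $G$, and a query to the lift costs one query to the function. Injective functions lift to functions hiding $K$, and functions hiding $L_i$ lift to functions hiding $H_i$. Thus an algorithm for $G$ solves task (1) of Corollary \ref{cor:lower}. Here $\ell=\log_pm$ satisfies $1\le\kappa-2\le\ell\le\kappa\le\log_2|A|$. We conclude that
$$
Q(G)\ge\kappa-2-\log_p\kappa-c_1.\qedhere
$$
\end{proof}

\subsection{The upper bound}

The plan is to draw random elements $g\in G$, keep those for which the $\langle g\rangle$-test passes, and stop once we have enough to generate $H$. The root rank controls both ways in which this can fail. It limits the number of elements outside $H$ that are likely to pass, and it limits the number of elements needed to generate $H$.

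\subsubsection{Counting roots}

For $g\in G$, let $k_H(g)=|\langle g\rangle:\langle g\rangle\cap H|$. This is the least $k\ge1$ with $g^k\in H$.

\begin{lem}\label{lem:roots}
If $H\le G$ and $t\ge\kappa+2$, then $\sum_{g\notin H}k_H(g)^{-t}\le3\cdot2^{\kappa-t}|H|$.
\end{lem}

\begin{proof}
The map $g\mapsto g^k$ is a composite of $p$-th power maps, one for each prime factor of $k$ counted with multiplicity. So its fibers have size at most $k^\kappa$, and at most $k^\kappa|H|$ elements satisfy $k_H(g)=k$. The sum is therefore at most $|H|\sum_{k\ge2}k^{\kappa-t}$. Finally, for $s\ge2$,
$$
\sum_{k\ge2}k^{-s}\le2^{-s}+\int_2^\infty u^{-s}\,du\le3\cdot2^{-s}.\qedhere
$$
\end{proof}

\subsubsection{Random generation}

Let $e(H)$ be the expected number of independent uniform elements of $H$ that must be drawn before they generate $H$.

\begin{thm}[Lucchini \cite{Luc}]\label{thm:luc}
If every Sylow subgroup of a finite group $H$ can be generated by $d$ elements, then $e(H)\le d+3$.
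\end{thm}

\begin{lem}\label{lem:gen}
Every subgroup $H\le G$ satisfies $e(H)\le\kappa+3$.
\end{lem}

\begin{proof}
Let $P$ be a Sylow $p$-subgroup of $H$, and let $d$ be its minimal number of generators. By the Burnside basis theorem, its Frattini subgroup $\operatorname{Frat}(P)$ has index $p^d$. The $p$-th power map sends $P$ into $\operatorname{Frat}(P)$ and has fibers of size at most $p^\kappa$. So $|P|\le p^\kappa|\operatorname{Frat}(P)|$, which gives $d\le\kappa$. Now apply Theorem \ref{thm:luc}.
\end{proof}

\subsubsection{Proof of the upper bound}

We prove the bound with error $1/6$, which will be useful below.

\begin{prop}\label{prop:upper}
Let $t=\lceil\kappa+\log_2(\kappa+3)+11\rceil$. There is a measurement of $\sigma_H^{\otimes t}$ that returns $H$ with probability at least $5/6$ for every $H\le G$.
\end{prop}

\begin{proof}
Put $n=\lceil12(\kappa+3)\rceil\le13(\kappa+3)$. Draw independent uniform elements $g_1,g_2,\dots$ of $G$, and apply the $\langle g_i\rangle$-tests in turn to the same $t$ copies. Stop when $n$ tests have passed, and output the subgroup generated by the corresponding $n$ elements. The test for $g=1$ always passes, so the procedure halts with probability one. It therefore defines a POVM indexed by the subgroups of $G$.

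Let $T$ be the position of the $n$-th term of the sequence that lies in $H$. If none of the first $T$ tests errs, the output is the subgroup generated by the first $n$ terms lying in $H$. These terms are independent and uniform in $H$. By Lemma \ref{lem:gen} and Markov's inequality, they fail to generate $H$ with probability at most $(\kappa+3)/n\le1/12$.

Now condition on the sequence. By Lemma \ref{lem:tests}, one of the first $T$ tests errs with probability at most
$$
4\sum_{i\le T,\ g_i\notin H}k_H(g_i)^{-t}.
$$
A fixed $g\notin H$ occurs on average $1/|H|$ times before the next term in $H$. So it occurs on average $n/|H|$ times among the first $T$ terms. Averaging over the sequence and using Lemma \ref{lem:roots}, the probability that a test errs is at most
$$
\frac{4n}{|H|}\sum_{g\notin H}k_H(g)^{-t}\le12n\,2^{\kappa-t}\le\frac{12\cdot13}{2^{11}}<\frac1{12}.
$$
The two failure probabilities add up to at most $1/6$.
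\end{proof}

Since $\kappa+3\le4\kappa$, we have $t\le\kappa+\log_2\kappa+14$. This completes the proof of Theorem \ref{thm:main}.

\medskip
\noindent\textbf{Remark.} Theorem \ref{thm:luc} relies on the classification of finite simple groups. The elementary bound $e(H)\le2\log_2|H|$ gives $S(G)\le\kappa+\log_2\log_2|G|+O(1)$ by the same proof. The lower bound does not use the classification.

\subsection{Decision and exact query complexity}

For deciding whether $H$ is trivial, only the roots of the identity matter. Put
$$
\kappa_0=\max_{p\text{ prime}}\ \log_p\#\{g\in G:g^p=1\}.
$$

\begin{thm}\label{thm:decision}
The bounded error query complexity of deciding whether $H=1$ lies between $\kappa_0-\log_2\kappa_0-c$ and $\kappa_0+7$.
\end{thm}

\begin{proof}
For the lower bound, repeat the proof in Section 5.1 with $h=1$. For the upper bound, test every subgroup of prime order on $t=\lceil\kappa_0\rceil+6$ copies, and declare $H$ trivial if no test passes. There are at most $p^{\kappa_0}$ subgroups of order $p$. By Lemma \ref{lem:tests}, the error probability is at most $4\sum_pp^{\kappa_0-t}\le12\cdot2^{-6}<1/3$.
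\end{proof}

The next result improves the exact bound $O(\log^4|G|)$ of \cite{EHK04} to $O(\log|G|)$, and is tight up to a constant factor for each group. The device of inverting a matrix of outcome probabilities comes from \cite{EHK04}. We combine it with amplitude amplification \cite{BHMT} and the Bernstein--Vazirani algorithm \cite{BV}.

\begin{thm}\label{thm:exact}
We have $Q_E(G)\le6(\kappa+\log_2\kappa+14)$. Consequently $Q_E(G)=\Theta(\kappa)$.
\end{thm}

\begin{proof}
Take $t$ and the measurement from Proposition \ref{prop:upper}. Let $M(H,K)$ be the probability of the outcome $K$ on $\sigma_H^{\otimes t}$. The matrix $M$ is stochastic, with diagonal entries at least $5/6$. In the operator norm on $\ell^\infty$ we thus have $\|I-M\|\le1/3$, and so $\|M^{-1}\|\le3/2$. Given a function $s$ from subgroups to $\{\pm1\}$, put
$$
q=\tfrac12\mathbf 1+\tfrac14M^{-1}s.
$$
The entries of $q$ lie in $[1/8,7/8]$, and $Mq=\frac12\mathbf 1+\frac14s$.

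Let $T_s$ be the following $t$-query unitary. It prepares $t$ copies of $|G|^{-1/2}\sum_g\ket{g,f(g)}$ and performs the measurement coherently on their first registers. On outcome $K$, it rotates a flag qubit so that the flag reads $1$ with probability $q(K)$. In the state $T_s\ket0$ the flag reads $1$ with probability $\sin^2\theta$, where $\theta=\pi/3$ if $s(H)=1$ and $\theta=\pi/6$ if $s(H)=-1$. Let $\Pi$ project onto the flag value $1$. The Grover operator
$$
Z_s=(2\ket0\bra0-I)\,T_s^{-1}(I-2\Pi)\,T_s
$$
rotates a plane containing $\ket0$ through the angle $2\theta$. Hence $Z_s^3\ket0=s(H)\ket0$, at a cost of $6t$ queries.

Choose an injection $\nu$ from the subgroups of $G$ to $\{0,1\}^b$. For $u\in\{0,1\}^b$, let $s_u(K)=(-1)^{u\cdot\nu(K)}$. Only the flag rotations in $Z_{s_u}^3$ depend on $u$. So the same $6t$ queries run $Z_{s_u}^3$ on a uniform superposition of all $u$. The result is $2^{-b/2}\sum_u(-1)^{u\cdot\nu(H)}\ket u\ket0$, and a Hadamard transform returns $\nu(H)$ with certainty. The matching lower bound follows from $Q_E(G)\ge Q(G)\ge1$ and Theorem \ref{thm:main}.
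\end{proof}

We do not know whether the terms $\pm\log_2\kappa$ in Theorem \ref{thm:main} can be removed, or whether $Q_E(G)=(1+o(1))\kappa$.

\section{New examples of hidden subgroup query complexity}\label{sec:6}

\subsection{The symmetric group}

\begin{thm}
$Q(S_n)=(\frac12+o(1))\,n\log_2n$. The same estimate holds for deciding whether the hidden subgroup is trivial.
\end{thm}

\begin{proof}
By a theorem of Scharf \cite{Scharf}, the function $h\mapsto\#\{g:g^p=h\}$ is a character of $S_n$. It is therefore largest at $h=1$, and $\kappa=\kappa_0$. The number of solutions of $g^p=1$ is
$$
\sum_{0\le j\le n/p}\frac{n!}{p^j\,j!\,(n-pj)!},
$$
which is $n^{(1-1/p+o(1))n}$ for fixed $p$. So $p=2$ contributes $(\frac12+o(1))\,n\log_2n$ to the maximum. The prime $3$ contributes less, since $2/(3\log_23)<0.43$. A prime $p\ge5$ contributes at most $\log_5n!<0.44\,n\log_2n$. Now apply Theorems \ref{thm:main} and \ref{thm:decision}.
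\end{proof}

\subsection{Generalized quaternion groups}

Roots of elements other than the identity cannot be left out of \eqref{eq:kappa}. The generalized quaternion group of order $2^n$ has a single involution, so $\kappa_0=1$. That involution has $2^{n-1}+2$ square roots, so $n-1<\kappa\le n$. Thus a constant number of queries decides whether the hidden subgroup is trivial, while identifying it takes $n\pm O(\log n)$ queries. Every abelian subquotient of this group has rank at most two.

\subsection{Heisenberg groups}

For odd $p$, the Heisenberg group of order $p^{2n+1}$ has exponent $p$. Hence $\kappa=2n+1$, and its hidden subgroup problem has query complexity $2n\pm O(\log(2n))$, uniformly in $p$. In contrast, a single query identifies an element of this group with probability at least $1-1/p$ from its action on column vectors \cite[Section 6.2]{CP}.

\section{Previously studied examples}\label{sec:7}

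\subsection{Abelian groups and Simon's problem}

In an abelian group, the nonempty fibers of the $p$-th power map are the cosets of its kernel. So $\kappa(G)$ is the rank of $G$. Theorem \ref{thm:main} recovers the theorem of Koiran, Nesme and Portier \cite{KNP07}, and shows that the constant of proportionality tends to one as the rank grows.

Simon's problem is the case of Theorem \ref{thm:prime} with $G=A=\Z_2^n$ and $m=2^n-1$. Even its decision version requires
$$
n-\log_2n-O(1)
$$
queries. The bound of \cite{KNP05} was $n/8+O(1)$, and Simon's algorithm uses $n+O(1)$ queries. That algorithm is therefore optimal including its leading constant.

\subsection{The dihedral group}

The dihedral group of order $2N$ has $N$ reflections. By Theorem \ref{thm:prime}, finding a hidden reflection, or merely detecting one, requires
$$
\log_2N-\log_2\log_2N-O(1)
$$
queries. Hence the $O(\log N)$-query algorithm of Ettinger and H{\o}yer \cite{EH} is optimal up to a constant factor. Moreover, the threshold found for coset states by Bacon, Childs and van Dam \cite{BCvD} holds for all query algorithms. Indeed, fix $\delta>0$. By Theorem \ref{thm:partition} and Lemma \ref{lem:inj}, an algorithm with at most $(1-\delta)\log_2N$ queries finds a random hidden reflection, with random labels, with probability at most $N^{-\min(\delta,1)+o(1)}$.

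\subsection{Hidden shifts}

Childs and Wocjan \cite{CW} proved that $\Omega(\log|\Gamma|)$ copies of the standard state are needed for the hidden shift problem over $\Gamma$. Theorem \ref{thm:shift} extends this to arbitrary queries and fixes the constant. For $\Gamma=S_n$, which is the black-box form of isomorphism testing for rigid graphs, the query complexity is $\log_2n!\pm O(\log n)$.

\end{document}
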